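\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathtools,hyperref}
\usepackage[OT2,T1]{fontenc}
\usepackage[british]{babel}
\usepackage[margin=1.2in]{geometry}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
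\newcommand{\dual}[1]{{#1}^{\wedge}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\wt}{\widetilde}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\begin{document}

\title{Counting nilpotent extensions by multiple invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Gundlach's version of Malle's conjecture with multiple invariants for all finite groups of nilpotency class at most two, over every number field, with a power saving and an explicit leading constant. We obtain the same formula for all nilpotent groups when the bounds on the invariants are at most fixed powers of one another, and for all supersolvable groups in an open cone.
\end{abstract}

\maketitle

\tableofcontents

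\section{Introduction}

\subsection{The conjecture}
Let $k$ be a number field with absolute Galois group $\Gamma$, and let $G$ be a non-trivial finite group of order $n$. A \emph{$G$-extension} of $k$ is a continuous surjection $\varphi:\Gamma\to G$. Write $\mu\subset\bar k^*$ for the group of roots of unity of order dividing a power of $n$. The group $\Gamma$ acts on $\mu$ through the cyclotomic character $\chi:\Gamma\to\prod_{p\mid n}\ZZ_p^*$, whose image we denote by $\Delta$. Let $G\times\Delta$ act on the set $G$ by
\[
(g,\delta)*t=g\,t^{1/\delta}g^{-1}.
\]
The orbits other than $\{1\}$ are the \emph{ramification types}. Let $\cC$ be the set of these.

Fix a compatible system $(\zeta_r)$ of primitive roots of unity in $\bar k$, and a decomposition group $\Gamma_v\subset\Gamma$ for each place $v$. For finite $v$, the tame quotient of $\Gamma_v$ is generated by a Frobenius element $\sigma_v$ and an inertia element $\tau_v$, subject to $\sigma_v\tau_v\sigma_v^{-1}=\tau_v^{q_v}$. Here $q_v$ is the size of the residue field, and we normalise $\tau_v$ to multiply the $r$-th roots of a uniformiser by $\zeta_r$. A tame homomorphism $\varphi_v:\Gamma_v\to G$ has \emph{type $c$} if $\varphi_v(\tau_v)\in c$. Let $\inv_c(\varphi)$ be the product of the $q_v$ over the places at which $\varphi$ is tame of type $c$.

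Away from wild places, every discriminant and Artin conductor is a monomial in these invariants. Following a question of Ellenberg and Venkatesh \cite[Question 4.5]{EV}, Gundlach proposed to bound them all separately.

\begin{conjecture}[{\cite[Conjecture 1.5]{Gun}}]
Let $0<\delta<1$. There is $C>0$ such that, as all the $X_c$ tend to infinity, the number of $G$-extensions $\varphi$ of $k$ with $\delta X_c<\inv_c(\varphi)\leq X_c$ for all $c\in\cC$ is asymptotic to $C\prod_cX_c$.
\end{conjecture}

This is the analogue for number fields of Peyre's proposal \cite[\S4]{Pey} to count rational points by all heights at once. Loughran and Santens \cite{LS24,LS26} have predicted the leading constant. To our knowledge, the conjecture has been established in the following cases only:
\begin{enumerate}
\item $G$ abelian, by Gundlach \cite{Gun};
\item $G=S_3$ and $k=\QQ$, in the form proved by Shankar and Thorne \cite{ST};
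\item $G=D_4$ and $k=\QQ$, when the $X_c$ grow at comparable rates, by Hansen and Zanoli \cite{HZ};
\item $G=Q_8$ and $k=\QQ$, with a power saving, by Hansen \cite{Han}.
\end{enumerate}

\subsection{The results}
Let $S$ be a finite set of places containing the archimedean places and those dividing $n$. Let $\Sigma\subseteq\prod_{v\in S}\Hom(\Gamma_v,G)$ be stable under conjugation by $G$ in each factor separately. Write $H_c(\varphi)$ for the part of $\inv_c(\varphi)$ coming from places outside $S$. For $\bX=(X_c)_{c\in\cC}$ with all $X_c\geq1$, put
\[
\cN(\bX)=\#\{\varphi\in\Hom(\Gamma,G): (\varphi_v)_{v\in S}\in\Sigma,\ 1<H_c(\varphi)\leq X_c\text{ for all }c\}.
\]
Every $\varphi$ counted here is surjective, since no proper subgroup of $G$ meets all conjugacy classes.

The Galois group permutes the conjugacy classes in a type $c$ transitively via $\chi$. Let $k_c$ be the corresponding subfield of $k(\zeta_n)$, and let $a_c(v)$ be its number of primes of degree one above $v$. Put $\lambda_v=\prod_c\zeta_{k_c,v}(1)^{-1}$ for finite $v$, where $\zeta_{k_c,v}$ is the factor at $v$ of the Dedekind zeta function, and put $\lambda_v=1$ for infinite $v$. Let $\cB$ be the unramified Brauer group of $BG$ modulo constants, a finite group which we describe in \S\ref{sec:brauer}. Let $\Sigma^{\cB}$ be the set of elements of $\Sigma$ orthogonal to $\cB$, each class being normalised to vanish on the trivial homomorphism. Define
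\begin{equation}\label{eq:constant}
\begin{split}
C_\Sigma={}&\frac{|G|\,|\cB|}{|\Hom(G,k^*)|}\cdot\frac{|\Sigma^\cB|}{|G|^{|S|}}\cdot\prod_{c}\Res_{s=1}\zeta_{k_c}(s)\\
&\times\prod_{v\in S}\lambda_v\prod_{v\notin S}\lambda_v\Bigl(1+\sum_c\frac{a_c(v)}{q_v}\Bigr).
\end{split}
\end{equation}
This is a Tamagawa volume of the Brauer--Manin set, of the shape proposed by Loughran and Santens. With $X_{\min}=\min_cX_c$, the formula we are after is
\begin{equation}\label{eq:main}
\cN(\bX)=\bigl(C_\Sigma+O(X_{\min}^{-\theta})\bigr)\prod_{c\in\cC}X_c .
\end{equation}
Throughout, $\theta>0$ and all implied constants may depend on $k,G,S$, and on $\epsilon$ where it appears.

\begin{theorem}\label{thm:two}
Let $G$ be nilpotent of class at most two. Then there is $\theta>0$ such that \eqref{eq:main} holds for all $\bX$. In particular, Gundlach's conjecture holds for $G$ over every number field.
\end{theorem}

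\begin{theorem}\label{thm:nil}
Let $G$ be nilpotent. Then there is $\theta>0$ such that, for every $K\geq1$, formula \eqref{eq:main} holds whenever $\max_cX_c\leq X_{\min}^K$. The implied constant depends on $K$.
\end{theorem}

\begin{theorem}\label{thm:super}
Let $G$ be supersolvable. Then there is $\theta>0$ such that \eqref{eq:main} holds whenever $(\log X_c)_c$ lies in a certain non-empty open cone.
\end{theorem}

Theorem \ref{thm:nil} covers boxes with sides $X_c=B^{u_c}$ for every choice of $u_c>0$, which is the range considered by Peyre. For nilpotent groups of class three or more we do not reach all the very lopsided boxes allowed in Gundlach's conjecture. Since $C_\Sigma>0$ exactly when $\Sigma^\cB\neq\emptyset$, Theorem \ref{thm:super} is a quantitative form, for constant groups, of the solution of the supersolvable Grunwald problem by Harpaz and Wittenberg \cite{HW}.

\begin{example}
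Take $G=Q_8$, $k=\QQ$ and $S=\{2,\infty\}$, with no local conditions. There are four types, each with $k_c=\QQ$, and $\cB=0$. There are $224$ local homomorphisms at $2$ and two at infinity. Thus \eqref{eq:constant} equals $\frac78\prod_{p>2}(1-1/p)^4(1+4/p)$, the constant found in \cite{Han}.
\end{example}

All three theorems are special cases of a single statement. Given an ordering $c_1,\dots,c_m$ of $\cC$, write $X_j=X_{c_j}$, and let $N_j$ be the normal subgroup generated by $c_1,\dots,c_j$. So $N_0=1$ and $N_m=G$. We call the ordering \emph{admissible} if $G$ has class at most two, or if every index $[N_j:N_{j-1}]$ is $1$ or a prime. In either case $G$ is supersolvable.

\begin{theorem}\label{thm:general}
Fix an admissible ordering. There is $\theta>0$ such that \eqref{eq:main} holds in each of the following situations.
\begin{enumerate}
\item $G$ is nilpotent and $X_i\leq X_j^K$ for all $i>j$. Here $K\geq1$ is arbitrary, and the implied constant depends on $K$.
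\item $X_i^K\leq X_j$ for all $i>j$, where $K$ is a sufficiently large constant.
\end{enumerate}
\end{theorem}

We prove this by comparing $m+1$ counting functions. The $j$-th of them counts $G/N_j$-extensions, each weighted by a Brauer--Manin volume of its local lifts to $G$. An exact identity expresses each function in terms of the next, together with extra terms from Brauer classes ramified along one new type. These terms cancel when we sum over the primes of that type.

The identity rests on Poisson summation for Galois cohomology, in the form due to Alberts and O'Dorney \cite{AO}. Frei, Loughran and Newton \cite{FLN} apply Poisson summation on the fibres of a quotient of an abelian group and then sum over the fibres. Alberts, Lemke Oliver, Wang and Wood \cite{ALOWW} sum over such fibres for non-abelian groups. In those works the sum over the fibres converges, whereas ours does not. Tracking Brauer classes along a normal series is an idea of Harpaz and Wittenberg \cite{HW}. We take the description of Brauer classes by central extensions, their residues, and the use of partially unramified classes from \cite{LS24,LS26}. The cancellation comes from Linnik's method of raising a character sum to a high power before applying a large sieve, as in Duke and Kowalski \cite{DK}.

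\subsection{Proof of Theorem \ref{thm:two}}
Every ordering is admissible. We order the types by decreasing size of $X_c$ and apply Theorem \ref{thm:general}(1) with $K=1$. As there are only finitely many orderings, \eqref{eq:main} follows.

To deduce the conjecture, partition $\prod_{v\in S}\Hom(\Gamma_v,G)$ into orbits $\Sigma$ under conjugation in each factor. On each orbit $\inv_c=d_{c,\Sigma}H_c$ for a constant $d_{c,\Sigma}$. Inclusion--exclusion in \eqref{eq:main} gives the conjecture with
\[
C=(1-\delta)^{|\cC|}\sum_\Sigma C_\Sigma\prod_cd_{c,\Sigma}^{-1}.
\]
The orbit of the trivial homomorphism contributes a positive amount. \qed

\subsection{Proofs of Theorems \ref{thm:nil} and \ref{thm:super}}
A supersolvable group has a series of normal subgroups with factors of prime order. List the types according to the first term of the series that contains them. Every $N_j$ is then a term of the series, no term is skipped, and so the ordering is admissible. Now apply the two parts of Theorem \ref{thm:general}. \qed

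\section{Preliminaries}

For a finite group $M$ we write $\dual M=\Hom(M,\mu)$. For a finite set of places $T\supseteq S$, we write $\Gamma_T$ for the Galois group of the maximal extension of $k$ unramified outside $T$.

\subsection{Brauer groups}\label{sec:brauer}
Let $N$ be a normal subgroup of $G$ and let $\rho\in\Hom(\Gamma,G/N)$. The group
\[
E_\rho=\{(g,\gamma)\in G\times\Gamma: gN=\rho(\gamma)\}
\]
is an extension of $\Gamma$ by $N$. Let $B(\rho)$ be the quotient of $\HH^2(E_\rho,\mu)$ by the image of $\HH^2(\Gamma,\mu)$.

A \emph{cover of $N$ over $E_\rho$} is a central extension $1\to\mu\to\wt N\to N\to1$ together with a continuous action of $E_\rho$ on $\wt N$ by automorphisms. The action is required to lift conjugation on $N$ and to be cyclotomic on $\mu$, and each $a\in N$ must act as conjugation by a lift $\tilde a\in\wt N$. Covers over $G\times\Delta$ are defined in the same way. An extension of $E_\rho$ by $\mu$ gives a cover by restriction. By \cite{Rat,Hue}, after passing to the limit over finite quotients, the sequence
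\[
\HH^2(\Gamma,\mu)\to\HH^2(E_\rho,\mu)\to\{\text{covers of $N$ over $E_\rho$}\}/{\cong}\ \to\HH^3(\Gamma,\mu)
\]
is exact. The last group vanishes as $k$ is a number field. We may therefore identify $B(\rho)$ with the group of isomorphism classes of covers under Baer sum. Twisting the action on $N\times\mu$ by a cocycle gives an exact sequence
\begin{equation}\label{eq:HS}
0\to\HH^1(k,\dual N)\to B(\rho)\to\HH^2(N,\mu).
\end{equation}
In particular $B(\rho)$ is killed by $n^2$.

Let $b\in B(\rho)$ have cover $\wt N$. The formula $e*\tilde t=(e\cdot\tilde t)^{1/\chi(e)}$ defines a second action of $E_\rho$, on the set $\wt N$. It commutes with multiplication by $\mu$ and lifts the action $*$ on $N$. For $t\in N$, the \emph{residue}
\[
\partial_tb(e)=(e*\tilde t)\,\tilde t^{-1}\in\mu
\]
is a character of the stabiliser of $t$, and it is additive in $b$. We say that $b$ is \emph{unramified along} a type $c\subset N$ if $\partial_tb=1$ for all $t\in c$. For $N=G$, the classes unramified along every type form the group $\cB$ in \eqref{eq:constant}; compare \cite[Theorem 1.8]{LS24}.

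Fix an embedding $\mu\subset\CC^*$, to be specified in \S\ref{sec:local}. For a type $c\subset N$, the $\mu$-torsors above the elements of $c$ span a monomial representation $W_c(b)$ of $E_\rho$ of dimension $|c|$, with
\begin{equation}\label{eq:trace}
\tr(e\mid W_c(b))=\sum_{t\in c,\ e*t=t}\partial_tb(e).
\end{equation}
Its space of $N$-invariants is an Artin representation $V_c(b)$ of $\Gamma$.

We call $\rho$ \emph{full} if $(\rho,\chi):\Gamma\to G/N\times\Delta$ is surjective, or equivalently if $E_\rho\to G\times\Delta$ is surjective.

\begin{lemma}\label{lem:covers}
Let $\rho$ be full and let $b\in B(\rho)$.
\begin{enumerate}
\item Suppose that $b$ is unramified along a set of types generating a subgroup $N'\subseteq N$. Then the action of $E_\rho$ on the preimage $\wt N'$ of $N'$ factors through $G\times\Delta$. There are only finitely many covers of $N'$ over $G\times\Delta$ up to isomorphism.
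\item The representation $V_c(b)$ has a trivial constituent if and only if $b$ is unramified along $c$. In that case it is the transitive permutation representation on the $N$-conjugacy classes in $c$.
\item If $G$ is supersolvable, then the image of $V_c(b)$ has order $O(1)$ and is abelian-by-supersolvable.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma^0$ be the kernel of $E_\rho\to G\times\Delta$. An element $e\in\Gamma^0$ acts trivially on $N$ and on $\mu$, so it acts on $\wt N$ through the character $t\mapsto\partial_tb(e)$ of $N$. In (1) this character kills a generating set of $N'$. The finiteness statement holds because $\HH^2(N',\mu)$ is finite and $G\times\Delta$ is topologically finitely generated.

As $E_\rho$ is transitive on $c$, the representation $W_c(b)$ is induced from $\partial_tb$ for any $t\in c$. This gives (2). It also bounds the image, since $\partial_tb$ has order dividing $n^2$. Finally $\Gamma^0$ acts diagonally on $W_c(b)$, and $G\times\Delta$ has supersolvable finite quotients.
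\end{proof}

\subsection{Local evaluation}\label{sec:local}
Let $L_v(\rho)$ be the set of homomorphisms $\varphi_v:\Gamma_v\to G$ lifting $\rho|_{\Gamma_v}$. Each gives a map $s:\Gamma_v\to E_\rho$, $\gamma\mapsto(\varphi_v(\gamma),\gamma)$. For $b\in\HH^2(E_\rho,\mu)$, put
\[
b(\varphi_v)=\exp(2\pi i\inv_vs^*b),
\]
where $\inv_v$ is the invariant map of local class field theory. This is unchanged if $\varphi_v$ is conjugated by $N$. For almost all $v$ it equals $1$ on all unramified lifts, since the class $s^*b$ is then inflated from $\widehat\ZZ$. If $\varphi=(\varphi_v)_v$ is a family of lifts, almost all unramified, put $\pair b\varphi=\prod_vb(\varphi_v)$. By reciprocity, this depends only on the class of $b$ in $B(\rho)$.

Let $v\notin S$. Wild inertia at $v$ is a pro-$\ell$ group with $\ell\nmid n$. It therefore lifts uniquely to any extension by $\mu$ and acts trivially on any cover, and we factor it out. In an extension of $\Gamma_v$ by $\mu$, choose lifts $\tilde\sigma,\tilde\tau$ of $\sigma_v,\tau_v$ and define $\xi\in\mu$ by
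\begin{equation}\label{eq:xi}
\tilde\sigma\tilde\tau\tilde\sigma^{-1}=(\xi\tilde\tau)^{q_v}.
\end{equation}
This is independent of the lifts and additive in the extension. The group $\HH^2(\Gamma_v,\mu)$ is generated by the cup products of the Kummer class of a uniformiser with the unramified character $\sigma_v\mapsto1\in\ZZ/r\ZZ$. Such a product has $\xi=\zeta_r^{-1}$ and invariant $\pm1/r$, with a sign independent of $v$ and $r$. We may thus choose the embedding $\mu\subset\CC^*$ so that $\xi=\exp(2\pi i\inv_v)$ for all $v\notin S$.

If $v\notin S$ and $\rho$ is unramified at $v$, then $(1,\tau_v)\in E_\rho$. We say that $b$ is \emph{unramified at $v$} if this element acts trivially on $\wt N$.

\begin{lemma}\label{lem:local}
Let $v\notin S$ and $b\in\HH^2(E_\rho,\mu)$.
\begin{enumerate}
\item Let $\varphi\in L_v(\rho)$ and $t=\varphi(\tau_v)$, and let $a\in N$ commute with $t$. Define $\varphi^a\in L_v(\rho)$ by $\sigma_v\mapsto\varphi(\sigma_v)a$ and $\tau_v\mapsto t$. Then
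\[
b(\varphi^a)=b(\varphi)\,\partial_ab(t,\tau_v)^{-1}.
\]
\item If $\rho$ is unramified at $v$ but $b$ is not, then the sum of $b(\varphi)$ over the unramified lifts $\varphi$ is zero.
\item If $\rho$ and $b$ are unramified at $v$, then $b$ takes a single value $b_0$ on the unramified lifts. Moreover, for each type $c\subset N$, the representation $V_c(b)$ is unramified at $v$ and
\[
\frac1{|N|}\sum_{\substack{\varphi\in L_v(\rho)\\ \text{of type }c}}b(\varphi)=b_0\tr(\sigma_v\mid V_c(b)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We compute \eqref{eq:xi} in the extension of $E_\rho$ defined by $b$, pulled back to $\Gamma_v$. For (1), we replace $\tilde\sigma$ by $\tilde\sigma\tilde a$ and use $\tilde a\tilde\tau\tilde a^{-1}=\partial_ab(t,\tau_v)^{-1}\tilde\tau$. Taking $t=1$ gives (2) and the first claim of (3).

For the rest of (3), let $\tilde\tau_0$ be a lift of $(1,\tau_v)$, which commutes with $\wt N$. Let $\varphi$ be a lift with $\varphi(\tau_v)=t\in c$, let $\tilde\sigma$ lift $e=(\varphi(\sigma_v),\sigma_v)$, and take $\tilde\tau=\tilde t\tilde\tau_0$. Then
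\[
\tilde\sigma\tilde\tau_0\tilde\sigma^{-1}=(b_0\tilde\tau_0)^{q_v},\qquad \tilde\sigma\tilde t\tilde\sigma^{-1}=(\partial_tb(e)\,\tilde t)^{q_v}.
\]
Hence $b(\varphi)=b_0\,\partial_tb(e)$. The lifts of type $c$ correspond to the pairs $(e,t)$ with $e$ above $\sigma_v$, $t\in c$ and $e*t=t$. Averaging \eqref{eq:trace} over the coset of $N$ above $\sigma_v$ gives the trace on the $N$-invariants.
\end{proof}

\subsection{Poisson summation}\label{sec:poisson}
Let $N'\subseteq N$ be normal in $G$, with $Z=N/N'$ abelian. Then $Z$ is a Galois module via $\rho$, and $Q=E_\rho/N'$ is an extension of $\Gamma$ by $Z$. Choose a cocycle $\omega\in Z^2(\Gamma,Z)$ for it. The pull-back of $\omega$ to $Q$ is the coboundary of the cochain $u:Q\to Z$ given by the $Z$-coordinate, up to sign. For $x\in Z^1(\Gamma,\dual Z)$, write $x\cup\omega=dh$ with $h\in C^2(\Gamma,\mu)$. Then $x\cup u+h$ is a $2$-cocycle on $Q$. Inflating it gives a homomorphism
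\[
\iota:\HH^1(k,\dual Z)\to B(\rho),
\]
which up to sign is the map induced by $\dual Z\subseteq\dual N$ and \eqref{eq:HS}. The value $\pair{\iota x}\varphi$ depends only on the reduction of $\varphi$ modulo $N'$.

Let $Y_v$ be the set of local lifts of $\rho$ to $G/N'$. The following is the Poisson formula of \cite{AO}, allowing for the possibility that there is no global lift.

\begin{lemma}\label{lem:poisson}
Let $T\supseteq S$ be finite, with $\rho$ unramified outside $T$. Let $f$ be a function on $\prod_{v\in T}Y_v$ that is invariant under conjugation by $Z$ in each factor. Then
\[
\sum_yf(y)=\frac{|Z|}{|(\dual Z)^\Gamma|}\sum_{x\in\HH^1(\Gamma_T,\dual Z)}\frac1{|Z|^{|T|}}\sum_{y_T\in\prod_{v\in T}Y_v}f(y_T)\pair{\iota x}{y_T}.
\]
On the left, $y$ runs over the lifts $\Gamma_T\to G/N'$ of $\rho$. On the right, $y_T$ is completed by arbitrary unramified lifts outside $T$.
\end{lemma}

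\begin{proof}
We may assume that $f$ is the indicator function of the orbit of one point $y_T$. The right-hand side is then
\begin{equation}\label{eq:GW}
\frac{|Z|\,|\HH^1(\Gamma_T,\dual Z)|}{|(\dual Z)^\Gamma|\prod_{v\in T}|Z^{\Gamma_v}|}
\end{equation}
if the character $x\mapsto\pair{\iota x}{y_T}$ is trivial, and is zero otherwise. The character is trivial if the orbit contains a global lift, by reciprocity.

Suppose conversely that it is trivial. We use the Poitou--Tate theorem \cite[Theorem I.4.10]{Mil}. The class of $\omega$ lies in $\Sha^2(k,Z)$, and $\omega=d(y_v^*u)$ locally. For $x\in\Sha^1(k,\dual Z)$, the sum $\sum_v\inv_v(x\cup y_v^*u+h)$ is, up to sign, the cochain formula for the Poitou--Tate pairing of $x$ and $\omega$. That pairing is perfect, so $\rho$ has a global lift $y_0$. Write $y_v=z_vy_0$ with local cocycles $z_v$. Then $(z_v)_v$ is orthogonal to $\HH^1(\Gamma_T,\dual Z)$ under the sum of the local cup products. By exactness of the Poitou--Tate sequence, some global class agrees with $z_v$ for $v\in T$ and is unramified elsewhere. Hence the orbit contains a global lift.

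In that case, the left-hand side is $|Z|/|Z^\Gamma|$ times the order of the kernel of $\HH^1(\Gamma_T,Z)\to\prod_{v\in T}\HH^1(k_v,Z)$. By the Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW}, this equals \eqref{eq:GW}.
\end{proof}

\subsection{Bounds for character sums}
For an Artin representation $V$, let $\fr_V$ be the product of the primes outside $S$ at which it is ramified. For a squarefree ideal $\fm$ prime to $S$ and $\fr_V$, put $\tr_V(\fm)=\prod_{v\mid\fm}\tr(\sigma_v\mid V)$. We say that $V$ is \emph{of size $D$} if its dimension is at most $D$ and its image is an abelian-by-supersolvable group of order at most $D$. Such groups are monomial \cite[Theorems 6.22 and 6.23]{Isa}.

\begin{proposition}\label{prop:sieve}
Fix $D\geq2$. There are $\theta_0>0$ and, for each $X\geq2$, a set $\cE(X)$ of irreducible Artin representations with the following properties.
\begin{enumerate}
\item For every $K\geq1$ we have
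\[
\sum_{\pi\in\cE(X),\ \Nm\fr_\pi\leq X^K}\frac1{\Nm\fr_\pi}\ll_KX^{-\theta_0}.
\]
\item Let $V$ be of size $D$, with no constituent that is trivial or in $\cE(X)$, and let $\fr$ be a multiple of $\fr_V$. Then, summing over squarefree $\fm$ prime to $S$ and $\fr$, we have
\[
\sum_{\Nm\fm\leq X}\tr_V(\fm)\ll(X\Nm\fr)^\epsilon X^{1-\theta_0}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P>D^4$ be a constant to be chosen, and put $\lambda=2\log D/\log P$. For $V$ of size $D^2$ and $\fr_V\mid\fr$, let $\psi_{V,\fr}$ be the completely multiplicative function on ideals which equals $\tr_V(\fp)$ at the primes $\fp\notin S$ with $\fp\nmid\fr$ and $\Nm\fp>P$, and is zero at the other primes. Then $|\psi_{V,\fr}(\fm)|\leq\Nm\fm^\lambda$.

Suppose that $V$ has no trivial constituent. By monomiality, $L(s,V)$ is a product of $O(1)$ entire Hecke $L$-functions, each of conductor $\ll\Nm\fr^{O(1)}$. The Dirichlet series of $\psi_{V,\fr}$ is $L(s,V)$ times an Euler product which converges absolutely and is $\ll\Nm\fr^{O(1)}$ for $\re s\geq3/4$. Perron's formula and the convexity bound \cite[Chapter 5]{IK} give
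\begin{equation}\label{eq:perron}
\sum_{\Nm\fm\leq Y}\psi_{V,\fr}(\fm)\ll_P\Nm\fr^{\kappa}\,Y^{1-\eta},
\end{equation}
as soon as $\lambda$ is small enough. Here $\kappa\geq1$ and $0<\eta<1$ depend only on $k$ and $D$.

Let $\Pi(R)$ be the set of non-trivial irreducible $\pi$ of size $D$ with $\Nm\fr_\pi\leq R$. By \cite{Sch}, the number of fields of bounded degree grows at most polynomially in the discriminant. So, enlarging $\kappa$, we have $|\Pi(R)|\ll R^\kappa$. Put $C=4\kappa/\eta$ and $\vartheta=1/(32C)$, and fix $P$ so that also $\lambda\leq\vartheta$. Write $\psi_\pi=\psi_{\pi,\fr_\pi}$ and $S_\pi(Y)=\sum_{\Nm\fm\leq Y}\psi_\pi(\fm)$.

For distinct $\pi,\pi'\in\Pi(R)$, the representation $\pi\otimes\overline{\pi'}$ is of size $D^2$ and has no trivial constituent. Thus, for $M\geq R^C$, the matrix with entries $\sum_{\Nm\fm\leq M}\psi_\pi(\fm)\overline{\psi_{\pi'}(\fm)}$ has absolute row sums
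\[
\ll M^{1+\lambda}+R^{3\kappa}M^{1-\eta}\ll M^{1+\vartheta}.
\]
By duality, for all complex numbers $a(\fm)$,
\begin{equation}\label{eq:LS}
\sum_{\pi\in\Pi(R)}\Bigl|\sum_{\Nm\fm\leq M}a(\fm)\psi_\pi(\fm)\Bigr|^2\ll M^{1+\vartheta}\sum_{\Nm\fm\leq M}|a(\fm)|^2 .
\end{equation}

Put $Y_0=X^{1/(2D)}$. Let $\cE(X)$ consist of the non-trivial irreducible $\pi$ of size $D$ such that $|S_\pi(Y)|>Y^{1-\vartheta}$ for some $Y\geq Y_0$.

\emph{(1)}: The sum is $\ll_K1$ for bounded $X$, so we may assume that $X$ is large in terms of $K$. By \eqref{eq:perron}, a value $Y$ as above satisfies $Y<\Nm\fr_\pi^C$. In particular $\Nm\fr_\pi>Y_0^{1/C}$. Fix $R$ with $Y_0^{1/C}\leq R\leq2X^K$, and consider $\pi\in\cE(X)\cap\Pi(R)$. Round $Y$ down to a number $Y'$ of the form $Y_0(1+R^{-3C\vartheta})^i$. As $Y-Y'\leq Y^{1-3\vartheta}$, this changes $S_\pi$ by $O(Y^{1-3\vartheta/2})$. Hence $|S_\pi(Y')|>\frac12Y'^{1-\vartheta}$. There are $\ll R^{3C\vartheta}\log R$ possible values of $Y'$.

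For each $Y'$, let $r\geq1$ be the least integer with $M=Y'^r\geq R^C$. Then $r\ll_K1$ and $M\leq R^{2C}$. By complete multiplicativity,
\[
S_\pi(Y')^r=\sum_{\Nm\fm\leq M}a(\fm)\psi_\pi(\fm),
\]
with $a(\fm)\ll_KM^{\vartheta/2}$ independent of $\pi$. By \eqref{eq:LS}, the number of $\pi$ belonging to $Y'$ is $\ll_KM^{4\vartheta}\leq R^{8C\vartheta}$. Altogether,
\[
|\cE(X)\cap\Pi(R)|\ll_KR^{12C\vartheta}\leq R^{1/2}.
\]
A dyadic decomposition bounds the sum in (1) by $O_K(Y_0^{-1/(2C)})$.

\emph{(2)}: Let $\pi_1,\dots,\pi_r$ be the constituents of $V$, with $r\leq D$. Comparing Euler factors shows that the summand is a Dirichlet convolution $h*\psi_{\pi_1}*\dots*\psi_{\pi_r}$, where
\[
\sum_\fa|h(\fa)|\Nm\fa^{-3/4}\ll\Nm\fr^\epsilon .
\]
Write $\fm=\fa\fm_1\cdots\fm_r$ accordingly, and note that $\sum_{\Nm\fm\leq X}|\psi_\pi(\fm)|/\Nm\fm\ll X^\epsilon$.

If $\Nm\fm_i\leq Y_0$ for all $i$, then $\Nm(\fm_1\cdots\fm_r)\leq X^{1/2}$. Summing over $\fa$ first, these terms contribute $\ll(X\Nm\fr)^\epsilon X^{7/8}$. Otherwise, let $i$ be the first index with $\Nm\fm_i>Y_0$. The sum over $\fm_i$ has the form $S_{\pi_i}(Y)-S_{\pi_i}(Y_0)$ with $Y=X\Nm\fm_i/\Nm\fm$ determined by the other variables, and so it is $\ll Y\,Y_0^{-\vartheta}$. These terms contribute $\ll(X\Nm\fr)^\epsilon X\,Y_0^{-\vartheta}$. We take $\theta_0=\vartheta/(2D)$.
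\end{proof}

\section{Proof of Theorem \ref{thm:general}}

We fix an admissible ordering. We may assume that all $X_j\geq2$, since otherwise $\cN(\bX)=0$ and \eqref{eq:main} is trivial.

\subsection{The counting functions}
Throughout, $\bm=(\fm_1,\dots,\fm_m)$ denotes a tuple of pairwise coprime squarefree ideals prime to $S$. We call it \emph{complete} if no $\fm_i$ is the unit ideal.

Let $\rho\in\Hom(\Gamma,G/N_j)$. Give each element of $L_v(\rho)$ the mass $1/|N_j|$. If $\rho$ is unramified at $v$, then its unramified lifts have total mass $1$. Let $U(\rho;\bm)\subseteq\prod_vL_v(\rho)$ be the set of $\varphi$ such that $(\varphi_v)_{v\in S}\in\Sigma$, $\varphi_v$ has type $c_i$ for $v\mid\fm_i$, and $\varphi_v$ is unramified at the remaining places. For $b\in B(\rho)$, put
\[
I(\rho,b;\bm)=\int_{U(\rho;\bm)}\pair b\varphi\,\mathrm d\varphi .
\]
We have the trivial bound
\begin{equation}\label{eq:trivial}
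I(\rho,b;\bm)\ll\Nm(\fm_1\cdots\fm_m)^\epsilon .
\end{equation}

\begin{lemma}\label{lem:full}
If $U(\rho;\bm)\neq\emptyset$, then $\rho$ is unramified outside $S$ and $\fm_{j+1}\cdots\fm_m$. If moreover $\bm$ is complete, then $\rho$ is full.
\end{lemma}

\begin{proof}
The first claim holds because $c_i\subset N_j$ for $i\leq j$. The group $\rho(\ker\chi)$ contains $\rho(\tau_v)$ for all $v\notin S$. If $\bm$ is complete, it therefore meets every conjugacy class of $G/N_j$, and so equals $G/N_j$.
\end{proof}

Let $B_j(\rho)\subseteq B(\rho)$ consist of the classes unramified along $c_1,\dots,c_j$. For full $\rho$ it has order $O(1)$, by Lemma \ref{lem:covers}(1). Let $w_j=|N_j|/|\Hom(N_j,k^*)^G|$, and define
\begin{equation}\label{eq:Mj}
M_j(\bX)=w_j\sum_{\substack{\bm\text{ complete}\\ \Nm\fm_i\leq X_i}}\ \sum_{\rho\in\Hom(\Gamma,G/N_j)}\ \sum_{b\in B_j(\rho)}I(\rho,b;\bm).
\end{equation}
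For $j=0$ the integral is $1$ if $\rho$ has the local behaviour prescribed by $\Sigma$ and $\bm$, and $0$ otherwise. Hence $M_0(\bX)=\cN(\bX)$. At the other end, $M_m(\bX)$ will give the main term.

\subsection{Passing to the next quotient}
In this subsection and the next we fix $1\leq j\leq m$ and write
\[
N'=N_{j-1},\qquad N=N_j,\qquad Z=N/N',\qquad c=c_j .
\]
For $t\in c$, let $A_t$ be the subgroup generated by $c$ if $G$ has class at most two, and let $A_t=\langle t\rangle$ otherwise. In both cases $A_t$ is abelian and $N=N'A_t$. Moreover, $A_t$ is generated by elements $t'\in c$ with $A_{t'}=A_t$.

We call a central extension of $N$ by $\mu$ \emph{flat} if the preimage of every $A_t$ is abelian. This is automatic when the $A_t$ are cyclic. For $\rho\in\Hom(\Gamma,G/N)$, let $B'(\rho)\subseteq B(\rho)$ be the subgroup of flat classes that are unramified along $c_1,\dots,c_{j-1}$. It contains the image of $\iota$. It also contains $B_j(\rho)$: if $b$ is unramified along $c$, then a lift of any $t\in c$ commutes with the preimage of $A_t$.

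\begin{lemma}\label{lem:sha}
We have $\Sha^2(k,\dual Z)=0$.
\end{lemma}

\begin{proof}
By Poitou--Tate duality, it suffices to show that $\Sha^1(k,Z)=0$. If $Z$ has prime order $p$, then it becomes constant over an extension of degree prime to $p$, and the claim follows from the Chebotarev density theorem.

Suppose that $G$ has class at most two. Write $Z$ additively and let $\bar t\in Z$ be the image of some $t\in c$. Then $\nu(\gamma)=\gamma\bar t-\bar t$ is a homomorphism $\Gamma\to Z^G$. As $Z$ is generated by $\bar t$ and $Z^G$, we have $(\gamma-1)Z=\langle\nu(\gamma)\rangle$. If a cocycle $z$ is everywhere locally trivial, then $z(\gamma)\in\langle\nu(\gamma)\rangle$ for all $\gamma$, again by Chebotarev. So $z$ is a homomorphism, and $z=\beta\circ\nu$ for an endomorphism $\beta$ of $\nu(\Gamma)$ preserving every cyclic subgroup. Such an endomorphism of a finite abelian group is multiplication by an integer. Hence $z$ is a coboundary.
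\end{proof}

If $y\in\Hom(\Gamma,G/N')$ lifts $\rho$, then $E_y\subseteq E_\rho$, and restriction maps $B'(\rho)$ to $B_{j-1}(y)$.

\begin{lemma}\label{lem:kernel}
Let $\rho$ be full.
\begin{enumerate}
\item The image of $\iota$ has index $O(1)$ in $B'(\rho)$. For every full lift $y$ of $\rho$, it is the kernel of $B'(\rho)\to B_{j-1}(y)$.
\item We have $w_{j-1}\,|Z|\,|\ker\iota|=w_j\,|(\dual Z)^\Gamma|$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{(1)}: By Lemma \ref{lem:covers}(1), each $b\in B'(\rho)$ gives a cover $\wt N'$ over $G\times\Delta$, and there are finitely many of these. As $E_y$ surjects onto $G\times\Delta$, both claims follow if we show that this cover is trivial exactly when $b$ is in the image of $\iota$. One direction is clear.

Suppose that $s:N'\to\wt N'$ is an equivariant splitting. Then $\wt N/s(N')$ is a central extension of $Z$ by $\mu$. It is abelian, being the image of the preimage of $A_t$. It splits, since $\mu$ is divisible at all primes dividing $n$. So $s$ extends to a splitting of $\wt N$. Thus $b$ comes from a cocycle with values in $\dual N$, and these values are trivial on $N'$.

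\emph{(2)}: Let $J$ be the image of $\dual N$ in $\dual{N'}$. A $G$-invariant character of $N'$ extends to $N=N'A_t$, because its restriction to $A_t\cap N'$ extends to $A_t$. As $\rho$ is full, we get $J^\Gamma=\Hom(N',k^*)^G$ and $(\dual N)^\Gamma=\Hom(N,k^*)^G$. By \eqref{eq:HS}, the cohomology of $0\to\dual Z\to\dual N\to J\to0$ gives the exact sequence
\[
0\to(\dual Z)^\Gamma\to\Hom(N,k^*)^G\to\Hom(N',k^*)^G\to\ker\iota\to0 .
\]
Comparing orders completes the proof.
\end{proof}

The restriction map need not be surjective. The next lemma shows that the classes it misses contribute nothing.

\begin{lemma}\label{lem:extend}
Let $y$ be a lift of $\rho$ to $G/N'$, let $b\in B_{j-1}(y)$, and let $\bm$ be complete. If $I(y,b;\bm)\neq0$, then $b$ is the restriction of a class in $B'(\rho)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:full}, $y$ is full. By Lemma \ref{lem:covers}(1), the cover $\wt N'$ of $b$ is a cover over $G\times\Delta$, so $E_\rho$ also acts on it. We must enlarge it to a flat cover of $N$ over $E_\rho$.

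\emph{Step 1: the extension of $N$.} For $t\in c$, the element $t\in G$ acts on the preimage of $A_t\cap N'$ through a character of $A_t\cap N'$. Under conjugation and invertible powering of $t$, this character is conjugated and raised to an invertible power. So it is trivial for all $t\in c$ or for none. Choose a place $v\mid\fm_j$. If $\varphi\in L_v(y)$ has $\varphi(\tau_v)=t$, then $(t,\tau_v)\in E_y$ acts on $\wt N'$ as $t$ does. If the characters were non-trivial, Lemma \ref{lem:local}(1) with $a\in A_t\cap N'$ would show that the sum of $b(\varphi)$ over the lifts of type $c$ is zero. This contradicts $I(y,b;\bm)\neq0$.

Fix $t\in c$ and write $A=A_t$. We have shown that $A$ acts trivially on the preimage of $A\cap N'$. This preimage is therefore abelian, and so there is a splitting $s:A\cap N'\to\wt N'$. The elements $(s(a)^{-1},a)$ with $a\in A\cap N'$ form a central subgroup of $\wt N'\rtimes A$. The quotient $\wt N$ is a flat central extension of $N$ by $\mu$. It contains $\wt N'$, and conjugation induces the given action of $N$ on $\wt N'$.

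\emph{Step 2: the obstruction to extending the action.} Any two extensions with the properties just listed are isomorphic, by a map inducing the identity on $\wt N'$ and on $N$. Indeed, their Baer difference has an $N$-equivariant splitting over $N'$, so it is pulled back from a central extension of $Z$. That extension is abelian by flatness, and so splits.

Let $\widehat E$ be the profinite group of pairs $(e,\phi)$, where $e\in E_\rho$ and $\phi$ is an automorphism of $\wt N$ inducing the action of $e$ on both $N$ and $\wt N'$. The uniqueness just proved, applied to $\wt N$ and its transport by $e$, shows that $\widehat E\to E_\rho$ is surjective. The kernel is $\dual Z$. Inner automorphisms embed $N$ in $\widehat E$ as a normal subgroup, and $\widehat E/N$ is an extension of $\Gamma$ by $\dual Z$. Let $\alpha\in\HH^2(k,\dual Z)$ be its class.

\emph{Step 3: the obstruction vanishes.} Let $v$ be any place and let $z\in Z^{\Gamma_v}$. Choose $g\in N$ above $z$ and $\tilde g\in\wt N$ above $g$. Conjugation by $g$ permutes $L_v(y)$. For $\varphi\in L_v(y)$, choose lifts $\phi_\gamma\in\widehat E$ of the elements $(\varphi(\gamma),\gamma)$, so that
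\[
\phi_\gamma\phi_{\gamma'}=\alpha(\gamma,\gamma')\phi_{\gamma\gamma'}
\]
for a cocycle representing the restriction of $\alpha$ to $\Gamma_v$. We have $g\varphi(\gamma)g^{-1}=u_\gamma\varphi(\gamma)$, where $u_\gamma\in N'$ is the image of $\tilde u_\gamma=\tilde g\,\phi_\gamma(\tilde g)^{-1}\in\wt N'$. The pull-backs of $b$ along $g\varphi g^{-1}$ and $\varphi$ differ by the cocycle
\[
\tilde u_\gamma\,\phi_\gamma(\tilde u_{\gamma'})\,\tilde u_{\gamma\gamma'}^{-1}
=\tilde g\,\bigl(\phi_\gamma\phi_{\gamma'}(\tilde g)\bigr)^{-1}\phi_{\gamma\gamma'}(\tilde g)\,\tilde g^{-1}
=\alpha(\gamma,\gamma')(z)^{-1}.
\]
Hence
\[
b(g\varphi g^{-1})=\exp\bigl(-2\pi i\inv_v(\alpha\cup z)\bigr)\,b(\varphi),
\]
with a factor independent of $\varphi$. The set $U(y;\bm)$ is stable under conjugation by $g$ at the single place $v$. Since $I(y,b;\bm)\neq0$, the factor must be $1$.

This holds for all $z\in Z^{\Gamma_v}$, so $\alpha$ is trivial at $v$ by local duality. Therefore $\alpha=0$ by Lemma \ref{lem:sha}. A splitting of $\widehat E/N\to\Gamma$ gives a subgroup of $\widehat E$ that contains $N$ and maps isomorphically to $E_\rho$. It makes $\wt N$ a flat cover over $E_\rho$, which restricts to $b$. Its residues at elements of $N'$ depend only on the action of $G\times\Delta$ on $\wt N'$, so it lies in $B'(\rho)$.
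\end{proof}

\begin{proposition}\label{prop:identity}
Let $\rho\in\Hom(\Gamma,G/N)$ and let $\bm$ be complete. Then
\[
w_{j-1}\sum_{y}\ \sum_{b\in B_{j-1}(y)}I(y,b;\bm)=w_j\sum_{b\in B'(\rho)}I(\rho,b;\bm),
\]
where $y$ runs over the lifts of $\rho$ to $G/N'$. Both sides have finitely many non-zero terms.
\end{proposition}

\begin{proof}
We may assume that $U(\rho;\bm)\neq\emptyset$, so that $\rho$ is full. Only full $y$ contribute to the left-hand side. Let $\mathcal R$ be a set of representatives for $B'(\rho)$ modulo the image of $\iota$. By Lemmas \ref{lem:kernel}(1) and \ref{lem:extend}, the left-hand side is
\[
w_{j-1}\sum_{b\in\mathcal R}\sum_yI(y,b|_{E_y};\bm).
\]
Fix $b\in\mathcal R$ and represent it in $\HH^2(E_\rho,\mu)$. Choose a finite set $T$ containing $S$ and the primes of $\bm$, outside which $b$ equals $1$ on all unramified lifts. For $y_T\in\prod_{v\in T}Y_v$, let $f(y_T)$ be the sum of $|N'|^{-|T|}\prod_{v\in T}b(\varphi_v)$ over the lifts $(\varphi_v)_{v\in T}$ of $y_T$ allowed by $\Sigma$ and $\bm$. This function is invariant under $Z$ in each factor, since $b(\varphi_v)$ is invariant under $N$. Lemma \ref{lem:poisson} gives
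\[
\sum_yI(y,b|_{E_y};\bm)=\frac{|Z|}{|(\dual Z)^\Gamma|}\sum_{x\in\HH^1(\Gamma_T,\dual Z)}I(\rho,b+\iota x;\bm).
\]
By Lemma \ref{lem:local}(2), we may extend the sum to all $x\in\HH^1(k,\dual Z)$, as the new terms vanish. Each class of $B'(\rho)$ then occurs $|\ker\iota|$ times as $b+\iota x$, and we conclude by Lemma \ref{lem:kernel}(2).
\end{proof}

\subsection{Cancellation}
We now show that the classes ramified along $c$ are negligible, provided that no $X_i$ is much larger than $X_j$. Put $\Lambda_j=1$ if $G$ is nilpotent, and $\Lambda_j=\prod_{i>j}X_i$ otherwise.

\begin{proposition}\label{prop:cancel}
There are $\theta_1,\kappa_1>0$ such that, for every $K\geq1$ and all $\bX$ with $\max_iX_i\leq X_j^K$, we have
\[
M_{j-1}(\bX)-M_j(\bX)\ll_K\Lambda_j^{\kappa_1}X_j^{-\theta_1}\prod_iX_i .
\]
\end{proposition}

\begin{proof}
By Proposition \ref{prop:identity}, the difference is given by \eqref{eq:Mj} with $b$ running over $B'(\rho)\setminus B_j(\rho)$, and with $\rho$ full. Fix the ideals $\fm_i$ with $i\neq j$. Let $\fr$ be their product, and let $T$ consist of $S$ and the primes dividing $\fr$. Write $\bm'$ for the tuple with the unit ideal in position $j$.

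We claim that $I(\rho,b;\bm)=0$ unless $b$ is unramified outside $T$. By Lemma \ref{lem:full}, we may assume that $\rho$ is unramified outside $T$. Suppose that $b$ is ramified at $v\notin T$. If $v\nmid\fm_j$, the claim is Lemma \ref{lem:local}(2). Suppose that $v\mid\fm_j$. The character of $N$ through which $(1,\tau_v)$ acts on $\wt N$ is non-trivial, and it kills $N'$. So it is non-trivial on $A_t$ for every $t\in c$. By flatness, its restriction to $A_t$ is $a\mapsto\partial_ab(t,\tau_v)$. Lemma \ref{lem:local}(1) then shows that the sum of $b(\varphi)$ over the lifts of type $c$ at $v$ vanishes. This proves the claim.

Next we count the remaining pairs $(\rho,b)$. By Lemma \ref{lem:kernel}(1), each $\rho$ carries $\ll|\HH^1(\Gamma_T,\dual Z)|$ classes $b\in B'(\rho)$ unramified outside $T$.

If $G$ is nilpotent, then $\dual Z$ has a filtration with factors $\mu_p$, and $G/N$ has a central series with factors $\ZZ/p\ZZ$. Both $\HH^1(\Gamma_T,\mu_p)$ and $\HH^1(\Gamma_T,\ZZ/p\ZZ)$ have order $\ll p^{|T|}$. So there are $\ll\Nm\fr^\epsilon$ pairs.

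In general, $\rho$ and $\zeta_n$ generate a field $F$ of bounded degree, with discriminant $\ll\Lambda_j^{O(1)}$ when $G$ is not nilpotent. There are $\ll\Lambda_j^{O(1)}$ choices for $\rho$ by \cite{Sch}. Restriction to $F$ and class field theory bound $|\HH^1(\Gamma_T,\dual Z)|$ by $O(\Nm\fr^\epsilon h_F)$, and the class number $h_F$ is $\ll\Lambda_j^{O(1)}$. In all cases there are thus $\ll_K\Lambda_j^{\kappa_1}X_j^\epsilon$ pairs, with $\kappa_1$ independent of $K$.

For such a pair, put $V=V_c(b)$. Lemma \ref{lem:local}(3) gives $\fr_V\mid\fr$ and
\[
I(\rho,b;\bm)=I(\rho,b;\bm')\tr_V(\fm_j).
\]
By Lemma \ref{lem:covers}, $V$ has no trivial constituent and is of size $D$, for some $D=O(1)$. We now sum over $\fm_j$, using \eqref{eq:trivial} for $I(\rho,b;\bm')$.

If no constituent of $V$ lies in $\cE(X_j)$, then the sum over $\fm_j$ is $\ll_KX_j^{1-\theta_0+\epsilon}$ by Proposition \ref{prop:sieve}(2); omitting the unit ideal changes it by $1$. Otherwise we use the trivial bound $O(X_j^{1+\epsilon})$. In that case $\fr_\pi\mid\fr$ for some $\pi\in\cE(X_j)$ with $\Nm\fr_\pi\leq X_j^{Km}$. By Proposition \ref{prop:sieve}(1), the number of tuples $\bm'$ for which this can happen is
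\[
\ll_KX_j^\epsilon\prod_{i\neq j}X_i\sum_\pi\frac1{\Nm\fr_\pi}\ll_KX_j^{-\theta_0+\epsilon}\prod_{i\neq j}X_i .
\]
The result follows with $\theta_1=\theta_0/2$.
\end{proof}

\subsection{Rescaling}
Proposition \ref{prop:cancel} loses a small power of the largest $X_i$, which is too much for lopsided boxes. However, $M_j(\bX)$ is almost linear in each of $X_1,\dots,X_j$ once that variable is large, so we can shrink these variables before we apply it. Write $M_j^*(\bX)=M_j(\bX)/\prod_iX_i$.

\begin{lemma}\label{lem:rescale}
There are $\kappa_2,\eta>0$ with the following properties.
\begin{enumerate}
\item Let $Y\geq1$. Suppose that $X_i=X_i'$ for $i>j$, and that for each $i\leq j$ either $X_i=X_i'$ or $\min(X_i,X_i')\geq Y$. Then
\[
M_j^*(\bX)-M_j^*(\bX')\ll Y^{-\eta}\prod_{i>j}X_i^{\kappa_2}.
\]
\item We have $M_m^*(\bX)=C_\Sigma+O(X_{\min}^{-\eta})$.
\end{enumerate}
\end{lemma}

\begin{proof}
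Put $R=\prod_{i>j}X_i$. In \eqref{eq:Mj}, fix $\fm_{j+1},\dots,\fm_m$, a full $\rho$ unramified outside $S$ and these ideals, and $b\in B_j(\rho)$. There are $\ll R^{O(1)}$ such choices. By Lemma \ref{lem:covers}(1), $b$ is unramified at every $v\notin S$ at which $\rho$ is. By Lemma \ref{lem:covers}(2), for $i\leq j$ the representation $V_i=V_{c_i}(b)$ is the permutation representation of a field $F_i/k$, of bounded degree and discriminant $\ll R^{O(1)}$. Lemma \ref{lem:local}(3) gives
\begin{equation}\label{eq:factor}
I(\rho,b;\bm)=I\bigl(\rho,b;(1,\dots,1,\fm_{j+1},\dots,\fm_m)\bigr)\prod_{i\leq j}\tr_{V_i}(\fm_i).
\end{equation}
The first factor is $\ll R$, by \eqref{eq:trivial}.

For $J\subseteq\{1,\dots,j\}$, let $\Phi_J(\bX)$ be the sum of $\prod_{i\in J}\tr_{V_i}(\fm_i)/X_i$ over the pairwise coprime squarefree ideals $(\fm_i)_{i\in J}$, prime to $S$ and $\fm_{j+1}\cdots\fm_m$, with $\Nm\fm_i\leq X_i$. The multiple Dirichlet series of $\prod_{i\in J}\tr_{V_i}(\fm_i)$ has Euler factors
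\[
1+\sum_{i\in J}\tr(\sigma_v\mid V_i)\,q_v^{-s_i}
\]
at the places not excluded. It therefore equals $\prod_{i\in J}\zeta_{F_i}(s_i)$ times a series whose coefficients $h(\mathbf a)$, indexed by tuples $\mathbf a=(\fa_i)_{i\in J}$, satisfy
\[
\sum_{\mathbf a}|h(\mathbf a)|\prod_{i\in J}\Nm\fa_i^{-3/4}\ll R .
\]
Let $U g_i(U)$ be the number of ideals of $F_i$ of norm at most $U$, and let $r_i$ be the residue of $\zeta_{F_i}$ at $1$. Perron's formula and the convexity bound give, for some $0<\eta\leq1/4$ and all $U>0$,
\[
r_i,\ g_i(U)\ll R^{O(1)},\qquad g_i(U)=r_i+O(R^{O(1)}U^{-\eta}).
\]
Now
\begin{equation}\label{eq:Phi}
\Phi_J(\bX)=\sum_{\mathbf a}h(\mathbf a)\prod_{i\in J}\frac{g_i(X_i/\Nm\fa_i)}{\Nm\fa_i}.
\end{equation}
Hence $\Phi_J(\bX)\ll R^{O(1)}$. Changing one variable at a time, we also get $\Phi_J(\bX)-\Phi_J(\bX')\ll R^{O(1)}Y^{-\eta}$.

Imposing $\fm_i\neq1$ by inclusion--exclusion, the normalised sum of the last factor of \eqref{eq:factor} becomes
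\begin{equation}\label{eq:IE}
\sum_{J\subseteq\{1,\dots,j\}}\Phi_J(\bX)\prod_{i\leq j,\ i\notin J}\frac{-1}{X_i}.
\end{equation}
Each term changes by $O(R^{O(1)}Y^{-\eta})$ when $\bX$ is replaced by $\bX'$. This proves (1).

For (2), take $j=m$. Then $R=1$, $\rho$ is trivial, $B_m(\rho)=\cB$ and $F_i=k_{c_i}$. Normalise each $b\in\cB$ to vanish on the trivial homomorphism. By Lemma \ref{lem:local}(3), it then equals $1$ on all unramified homomorphisms outside $S$. By orthogonality of characters, the sum over $b$ of the first factor of \eqref{eq:factor} is $|\cB|\,|\Sigma^\cB|/|G|^{|S|}$. By \eqref{eq:Phi}, the expression \eqref{eq:IE} equals
\[
\prod_ir_i\cdot\prod_{v\in S}\lambda_v\prod_{v\notin S}\lambda_v\Bigl(1+\sum_c\frac{a_c(v)}{q_v}\Bigr)+O(X_{\min}^{-\eta}).
\]
As $w_m=|G|/|\Hom(G,k^*)|$, we obtain the constant \eqref{eq:constant}.
\end{proof}

\subsection{Completion of the proof}
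Fix $1\leq j\leq m$. In both situations of Theorem \ref{thm:general} we have $X_i\leq X_j^K$ for all $i\geq j$. Put $Y=X_j^{K'}$, where $K'=\max\{K,(mK\kappa_2+1)/\eta\}$. Define $\bX'$ by
\[
X_i'=\min(X_i,Y)\quad\text{for }i<j,\qquad X_i'=X_i\quad\text{for }i\geq j .
\]
Lemma \ref{lem:rescale}(1), applied at the levels $j-1$ and $j$, gives
\[
M_{j-1}^*(\bX)=M_{j-1}^*(\bX')+O(X_j^{-1}),\qquad M_j^*(\bX)=M_j^*(\bX')+O(X_j^{-1}).
\]
Every entry of $\bX'$ is at most $X_j^{K'}$. So Proposition \ref{prop:cancel} applies to $\bX'$ and yields
\[
M_{j-1}^*(\bX)-M_j^*(\bX)\ll_K\Lambda_j^{\kappa_1}X_j^{-\theta_1}+X_j^{-1}.
\]
In situation (1) we have $\Lambda_j=1$. In situation (2) we have $\Lambda_j\leq X_j^{m/K}$, and we take $K\geq2m\kappa_1/\theta_1$. In either case the right-hand side is $\ll X_{\min}^{-\theta}$, with $\theta=\min\{\theta_1/2,\eta\}$.

Summing over $j$, and using $M_0(\bX)=\cN(\bX)$ together with Lemma \ref{lem:rescale}(2), we arrive at \eqref{eq:main}. \qed

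\begin{thebibliography}{xx}

\bibitem{ALOWW}
B. Alberts, R. J. Lemke Oliver, J. Wang, M. M. Wood,
Inductive methods for counting number fields. Preprint, 2025.

\bibitem{AO}
B. Alberts, E. O'Dorney,
Harmonic analysis and statistics of the first Galois cohomology group.
\emph{Res. Math. Sci.} \textbf{8} (2021). \texttt{arXiv:2102.11223}.

\bibitem{DK}
W. Duke, E. Kowalski,
A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations.
\emph{Invent. Math.} \textbf{139} (2000), 1--39.

\bibitem{EV}
J. S. Ellenberg, A. Venkatesh,
Counting extensions of function fields with bounded discriminant and specified Galois group.
\emph{Geometric methods in algebra and number theory}, Progr. Math. 235, Birkh\"auser, 2005, 151--168.

\bibitem{FLN}
C. Frei, D. Loughran, R. Newton,
The Hasse norm principle for abelian extensions -- corrigendum. Preprint, 2023.

\bibitem{Gun}
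F. Gundlach,
Malle's conjecture with multiple invariants. \texttt{arXiv:2211.16698}.

\bibitem{Han}
W. Hansen,
Counting quaternion extensions by multi-heights. \texttt{arXiv:2610.18815}.

\bibitem{HZ}
W. Hansen, A. Zanoli,
Counting $D_4$-field extensions by multi-invariants. Preprint, 2025.

\bibitem{HW}
Y. Harpaz, O. Wittenberg,
Z\'ero-cycles sur les espaces homog\`enes et probl\`eme de Galois inverse.
\emph{J. Amer. Math. Soc.} \textbf{33} (2020), 775--805.

\bibitem{Hue}
J. Huebschmann,
Group extensions, crossed pairs and an eight term exact sequence.
\emph{J. Reine Angew. Math.} \textbf{321} (1981), 150--172.

\bibitem{Isa}
I. M. Isaacs,
\emph{Character theory of finite groups}. Academic Press, New York, 1976.

\bibitem{IK}
H. Iwaniec, E. Kowalski,
\emph{Analytic number theory}. Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{LS24}
D. Loughran, T. Santens,
Malle's conjecture and Brauer groups of stacks. \texttt{arXiv:2412.04196}.

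\bibitem{LS26}
D. Loughran, T. Santens,
The leading constant in Malle's conjecture. \texttt{arXiv:2606.04983}.

\bibitem{Mil}
J. S. Milne,
\emph{Arithmetic duality theorems}. Second edition, BookSurge, 2006.

\bibitem{NSW}
J. Neukirch, A. Schmidt, K. Wingberg,
\emph{Cohomology of number fields}. Second edition, Springer, 2008.

\bibitem{Pey}
E. Peyre,
Beyond heights: slopes and distribution of rational points.
\emph{Arakelov geometry and Diophantine applications}, Lecture Notes in Math. 2276, Springer, 2021.

\bibitem{Rat}
J. G. Ratcliffe,
Crossed extensions.
\emph{Trans. Amer. Math. Soc.} \textbf{257} (1980), 73--89.

\bibitem{Sch}
W. M. Schmidt,
Number fields of given degree and bounded discriminant.
\emph{Ast\'erisque} \textbf{228} (1995), 189--195.

\bibitem{ST}
A. Shankar, F. Thorne,
On the asymptotics of cubic fields ordered by general invariants. Preprint, 2024.

\end{thebibliography}
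\end{document}
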